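\documentclass[12pt]{amsart}
\usepackage[margin=30mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cT}{\mathcal T}
\newcommand{\cI}{\mathcal I}
\newcommand{\cE}{\mathcal E}
\newcommand{\cX}{\mathcal X}
\newcommand{\ex}{\operatorname{ex}}
\newcommand{\Av}{\operatorname{Av}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\eps}{\varepsilon}

\title[Hyperbolic spin glasses in a field]
{The Edwards--Anderson spin glass on hyperbolic lattices has a continuum
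of pure states in a magnetic field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Edwards--Anderson spin glass on any periodic tiling of the
hyperbolic plane has a continuum of pure Gibbs states at low temperature in
every sufficiently weak uniform magnetic field. The couplings may have any
symmetric nonatomic law with finite mean, and the result extends to periodic
graphs over sofic groups with positive first $\ell^2$-Betti number. The proof
chooses a double cover of a finite model after looking at the couplings. A
counting argument shows that this choice gains an extensive amount of energy,
and the loss of that gain under resampling rules out a countable set of pure
states. We also show that the energy densities of ergodic ground states form a
set of positive outer measure, which is impossible on an amenable graph.
\end{abstract}

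\maketitle

\section{Introduction}

A magnetic field removes the spin-flip symmetry of an Ising model. Any
coexistence of phases that survives it must therefore have another cause. For
the ferromagnet the cause is geometric. Jonasson and Steif proved that a
quasi-transitive graph carries several Gibbs states in some nonzero field
exactly when it is nonamenable \cite{JS}. On such a graph the surface tension
of a droplet is comparable to its volume, and it outweighs a weak field.

The same question for the Edwards--Anderson spin glass \cite{EA} is a
long-standing point of dispute. Mean-field theory predicts many states below
the de Almeida--Thouless line \cite{AT}, whereas the droplet theory of
Euclidean lattices predicts a single state in every nonzero field \cite{FH}.
On the Bethe lattice, the transition was analyzed rigorously in zero field in
\cite{CCST} and in a field in \cite{CCST2}; ground states on trees are studied
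in \cite{Tessler,Baumler}. Franz, Parisi and Ricci-Tersenghi recently proved
replica symmetry breaking in a Gaussian field for one-dimensional long-range
models \cite{FPR}. For the nearest-neighbor model on $\mathbb Z^d$ in a
Gaussian field, Aronow, Lopatto, Marinari and Parisi identified the local
overlap law as $d\to\infty$ \cite{ALMP}. As they point out, this leaves open
the number of pure states for each fixed $d$.

Tilings of the hyperbolic plane lie between trees and Euclidean lattices. They
are nonamenable, but they are one-ended and every face can be frustrated. The
ferromagnet on these graphs has uncountably many pure states at low
temperature \cite{SS,DCL}. For the spin glass, Placke and Breuckmann found
numerical evidence of a transition in zero field \cite{PB}. We know of no
earlier proof that the spin glass on these lattices has more than one Gibbs
state in a nonzero field.

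Let $G=(V,E)$ be an infinite connected locally finite simple graph. Let
$\Gamma$ be a group of automorphisms that acts freely on $V$ with finitely
many orbits. Let $\lambda$ be a symmetric nonatomic probability measure on
$\R$ with
\[
 m:=\int|y|\,d\lambda(y)<\infty ,
\]
and let the couplings $J=(J_e)_{e\in E}$ have law $P:=\lambda^{\otimes E}$.
For $\sigma\in\{\pm1\}^V$ and an edge $e=uv$, put
$\sigma_e:=\sigma_u\sigma_v$. The model has formal weight
$\exp(\beta H(J,\sigma))$, where
\[
 H(J,\sigma)=\sum_{e}J_e\sigma_e+h\sum_v\sigma_v .
\]
We call $H$ the energy, so that with our sign convention ground states
maximize it. We write $\cG(J)$ for the set of Gibbs states and $\ex\cG(J)$ for
its extreme points, the pure states.

In this paper we settle the question on all periodic hyperbolic tilings. The
difficulty is that the Peierls argument is unavailable: a spin glass can have
large droplets that cost almost nothing to flip. We replace surface tension by
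a topological resource. A large closed hyperbolic surface has exponentially
many double covers, all of which look locally like the plane, and one of them
suits the given couplings much better than a typical one does.

\begin{theorem}\label{thm:main}
Suppose that $\Gamma$ is sofic and $b_1^{(2)}(\Gamma)>0$. There is
$\theta=\theta(G,\Gamma,\lambda)>0$ such that, whenever $\beta>0$ and
$h\in\R$ satisfy
\begin{equation}\label{eq:region}
 |h|+\frac{\log2}{\beta}<\theta ,
\end{equation}
the set $\ex\cG(J)$ has the cardinality of the continuum for $P$-almost
every $J$.
\end{theorem}

At zero temperature the states can be told apart by their energy density.
Ground-state ensembles and their energy densities are defined in
Section~\ref{sec:ensembles}.

\begin{theorem}\label{thm:ground}
Under the same assumptions, let $|h|<\theta$. Then the energy densities of the
ergodic ground-state ensembles form a set of positive Lebesgue outer measure.
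Moreover, almost every $J$ has a continuum of ground states.
\end{theorem}

\begin{corollary}\label{cor:lattices}
Both theorems hold for the graph of any tiling of the hyperbolic plane by
compact polygons that is invariant under a discrete cocompact group of
isometries. In particular they hold for every lattice $\{p,q\}$ with
$1/p+1/q<1/2$.
\end{corollary}

No largeness of the degree or of the isoperimetric constant is needed. The
proof of Theorem~\ref{thm:main} has three steps. An isolation lemma shows that
the best double cover gains energy proportional to the volume. We then
resample the couplings on that cover. The free energy must fall, and a local
limit gives an invariant ensemble of pure states whose free energy has
negative drift. Finally, we show that the drift of every ensemble vanishes if
there are only countably many pure states.

Several ingredients have precedents. Placke and Breuckmann observed that a
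hyperbolic surface has an extensive number of independent twists, and they
studied the model obtained by summing over them \cite{PB}. Thermodynamics on
sofic approximations has been used to detect nonuniqueness by Alpeev
\cite{Alpeev}; see also Shriver \cite{Shriver}. Covariance of states under
local changes of the couplings goes back to Aizenman and Wehr \cite{AW}, and
Arguin and Damron used such changes to count ground states \cite{AD}.

\medskip
\noindent\textbf{Organization of the paper.}
Section~2 introduces ensembles and their drift. Section~3 describes finite
models and their double covers. Section~4 proves the isolation lemma and the
energy gap. Section~5 constructs the random covers and their local limits.
Section~6 produces an ensemble with negative drift, and Section~7 shows that
countability forces zero drift. Section~8 proves the main results. Section~9
treats amenable graphs and states the limits of the method. Appendix~A counts
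the double covers.

\section{Gibbs states and invariant ensembles}\label{sec:ensembles}

Fix a set $V_0$ of orbit representatives and a vertex $o\in V_0$. Put
$k:=|V_0|$, and let $D$ be the maximal degree of $G$. For a function $f$ on
$E$ we write
\[
 \Av_e f(e):=\frac1{2k}\sum_{v\in V_0}\sum_{e\ni v}f(e).
\]
Thus $\Av_e1\le D/2$. The group $\Gamma$ is infinite and has finite edge
stabilizers, so $P$ is ergodic. Consequently, if an invariant measure has
marginal $P$, then so do almost all of its ergodic components.

\subsection{Gibbs states}

For finite $\Lambda\subset V$, let $\gamma^J_\Lambda(\cdot\mid\sigma)$ be the
finite-volume Gibbs measure in $\Lambda$ with boundary condition $\sigma$. A
Gibbs state is a probability measure fixed by all these kernels. We use the
following standard facts \cite[Chapter~7]{Georgii}.

\begin{enumerate}
\item[(G1)] The set $\cG(J)$ is compact, convex and metrizable in the weak
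topology. Hence $\ex\cG(J)$ is a Polish space. A Gibbs state is pure if and
only if it is tail trivial.
\item[(G2)] Let $\mu\in\cG(J)$ and $\Lambda_j\uparrow V$. For $\mu$-almost
every $\sigma$, the measures $\gamma^J_{\Lambda_j}(\cdot\mid\sigma)$ converge
weakly to a pure state. The limit is almost surely $\mu$ if and only if $\mu$
is pure.
\end{enumerate}

It follows that $\cX:=\{(J,\alpha):\alpha\in\ex\cG(J)\}$ is a Borel set. If
$J$ and $J'$ differ on finitely many edges, put
\[
 (T_{J,J'}\alpha)(f):=\frac{\alpha(fw)}{\alpha(w)},\qquad
 w(\sigma):=\exp\Bigl(\beta\sum_e(J'_e-J_e)\sigma_e\Bigr).
\]
This is a homeomorphism from $\cG(J)$ onto $\cG(J')$. It preserves null sets,
and hence tail triviality. So it restricts to a homeomorphism from
$\ex\cG(J)$ onto $\ex\cG(J')$.

\subsection{Ensembles and drift}

\begin{definition}
A \emph{pure-state ensemble} is a $\Gamma$-invariant probability measure
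$\rho$ on $\cX$ whose first marginal is $P$. Its \emph{drift} is
\[
 \mathcal D(\rho):=\Av_e\int d_e\,d\rho,\qquad
 d_e(J,\alpha):=\int\log\alpha\bigl(e^{\beta(y-J_e)\sigma_e}\bigr)
 \,d\lambda(y).
\]
\end{definition}

The quantity $d_e$ is the expected change of free energy when $J_e$ is
resampled. It satisfies $|d_e|\le\beta(m+|J_e|)$.

\begin{definition}
A configuration $\sigma$ is a \emph{ground state} for $J$ if no change of
finitely many spins increases $H$. A \emph{ground-state ensemble} is a
$\Gamma$-invariant law $\nu$ of a pair $(J,\sigma)$ such that $J$ has law $P$
and $\sigma$ is almost surely a ground state for $J$. Its \emph{energy density}
is $\int U\,d\nu$, where
\[
 U(J,\sigma):=\Av_eJ_e\sigma_e+\frac hk\sum_{v\in V_0}\sigma_v .
\]
\end{definition}

\section{Finite models and their double covers}

From here through Section~8 we assume that $\Gamma$ is sofic and that
\[
 b:=b_1^{(2)}(\Gamma)/k>0 .
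\]
For a finite graph $X$ we write $|X|$ for its number of vertices.

\subsection{Charts}

Label each vertex and each oriented edge of $G$ by its $\Gamma$-orbit. Since
the action is free, the edges leaving a vertex have distinct labels. Let $X$
be a finite simple graph with labels from the same sets. A vertex $x$ of $X$
is \emph{$r$-good} if the subgraph induced on its ball of radius $r$ is
isomorphic, as a rooted labelled graph, to such a ball in $G$. If $x$ has the
label of $o$, there is then a unique labelled isomorphism
\[
 \varphi_x:B_G(o,r)\longrightarrow B_X(x,r),\qquad \varphi_x(o)=x,
\]
which we call the \emph{chart} at $x$.

\begin{definition}
A \emph{model sequence} is a sequence $(X_n)$ of finite labelled graphs of
maximal degree at most $D$ such that, for every $r$, the proportion of
$r$-good vertices tends to one.
\end{definition}

Soficity provides model sequences. Given approximate right actions of $\Gamma$
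on finite sets $\Omega_n$, take the vertex set $\Omega_n\times V_0$. Join
$(\omega,v)$ to $(\omega g,v')$ whenever $v$ is adjacent to $gv'$ in $G$, and
delete the edges near points where the finitely many relevant relations fail.
If $\Gamma$ is residually finite, one can simply use finite quotients of $G$.

\begin{lemma}\label{lem:base}
Let $(X_n)$ be a model sequence, and let $O_n$ be the set of vertices of $X_n$
with the label of $o$. Fix $v\in V$ and $g\in\Gamma$. After discarding
$o(|X_n|)$ vertices, the map $x\mapsto\varphi_x(v)$ is a bijection from $O_n$
onto the vertices with the label of $v$, and
\[
 \varphi_{\varphi_x(go)}(v)=\varphi_x(gv).
\]
In particular, $|O_n|=(1+o(1))|X_n|/k$.
\end{lemma}

\begin{proof}
Fix a path from $o$ to $v$. If $x$ is $r$-good for a large enough fixed $r$,
then $\varphi_x(v)$ is reached from $x$ by following the labels of this path.
Following the reversed path gives the inverse map. The displayed identity
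follows by concatenating paths.
\end{proof}

\subsection{Twists}

For a finite graph $X$, let $Z_L(X)$ be the group of all
$c\in\{\pm1\}^{E(X)}$ whose product around every cycle of length at most $L$
equals $1$. It contains the subgroup
\[
 B(X):=\bigl\{(\sigma_e)_{e\in E(X)}:\sigma\in\{\pm1\}^{V(X)}\bigr\}.
\]
Each $c\in Z_L(X)$ defines a double cover $X^c$. Its vertex set is
$V(X)\times\{\pm1\}$, and $(u,s)$ is joined to $(v,c_{uv}s)$ for every edge
$uv$ of $X$. Labels are lifted from $X$. After orienting $X$, we index the
edges of $X^c$ by $E(X)\times\{\pm1\}$.

\begin{lemma}\label{lem:cover}
Let $c\in Z_L(X)$ and $2r+1\le L$. The covering map sends every ball of radius
$r$ in $X^c$ isomorphically onto the corresponding ball in $X$. Consequently,
if $(X_n)$ is a model sequence, $L_n\to\infty$ and $c_n\in Z_{L_n}(X_n)$, then
$(X_n^{c_n})$ is a model sequence.
\end{lemma}

\begin{proof}
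The cycle space of a ball of radius $r$ is generated by the fundamental cycles
of a breadth-first spanning tree. These have length at most $2r+1$. Hence the
product of $c$ around any cycle in the ball is $1$, and the preimage of the
ball consists of two disjoint copies of it.
\end{proof}

The Betti number enters only through the next lemma, which is proved in
Appendix~A. For a quotient of a tiling by a surface group, it expresses the
fact that the genus is proportional to the area.

\begin{lemma}\label{lem:twists}
For every model sequence $(X_n)$ there are $L_n\to\infty$ such that
\[
 [Z_{L_n}(X_n):B(X_n)]\ge2^{b|X_n|/2}
\]
for all sufficiently large $n$.
\end{lemma}

\section{Near-optimal configurations and the energy gap}

For nonempty $\cT\subset\{\pm1\}^N$ and $J\in\R^N$, put
\[
 M(\cT,J):=\max_{\tau\in\cT}\langle J,\tau\rangle .
\]
When the coordinates of $J$ are independent with law $\lambda$, we write simply
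$M(\cT)$.

The following lemma is an approximate relative of the isolation lemma of
Mulmuley, Vazirani and Vazirani \cite{MVV}. For Gaussian couplings a similar
bound can be obtained from Sudakov's minoration.

\begin{lemma}\label{lem:isolation}
For every $\kappa>0$ there is $\eta=\eta(\kappa,\lambda)>0$ such that, for all
$N$ and all nonempty $\cT\subset\{\pm1\}^N$,
\[
 \E\,\#\{\tau\in\cT:\langle J,\tau\rangle\ge M(\cT)-\eta N\}\le e^{\kappa N}.
\]
\end{lemma}

\begin{proof}
Write $J_i=Q(g_i)$, where the $g_i$ are independent standard Gaussians and $Q$
is the quantile transform. Since $\lambda$ has no atoms, $Q$ is strictly
increasing. Let $p$ be the standard Gaussian density. For $\eps>0$ put
\[
 p_\eps(z):=\max_{|y-z|\le\eps}p(y),\qquad
 \psi(z):=Q(z+\eps)-Q(z-\eps)>0 .
\]
Choose $\eps$ so that $\int p_\eps=1+2\eps/\sqrt{2\pi}<e^{\kappa/2}$. By
dominated convergence, choose $s>0$ so that
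\begin{equation}\label{eq:s}
 \int p_\eps(z)\bigl(1+e^{-s\psi(z)}\bigr)\,dz\le e^{\kappa/2}.
\end{equation}
Set $\eta:=\kappa/(2s)$.

We apply $Q$ to vectors coordinatewise. For $\tau\in\cT$ let
\[
 A_\tau:=\{g\in\R^N:\langle Q(g),\tau\rangle\ge M(\cT,Q(g))-\eta N\}.
\]
We claim that the shifted sets $A_\tau+\eps\tau$ have little overlap. Suppose
that $z$ lies in both $A_\tau+\eps\tau$ and $A_{\tau'}+\eps\tau'$. Then
\[
 \langle Q(z-\eps\tau),\tau'-\tau\rangle\le\eta N,\qquad
 \langle Q(z-\eps\tau'),\tau-\tau'\rangle\le\eta N .
\]
Adding these inequalities gives
\[
 \sum_{i:\,\tau_i\ne\tau'_i}\psi(z_i)\le\eta N .
\]
Given $\tau$, the vector $\tau'$ is determined by the set on which it differs
from $\tau$. So the number $n(z)$ of shifted sets containing $z$ satisfies
\[
 n(z)\le\sum_{S\subset\{1,\dots,N\}}
 \exp\Bigl(s\eta N-s\sum_{i\in S}\psi(z_i)\Bigr)
 =e^{\kappa N/2}\prod_{i=1}^N\bigl(1+e^{-s\psi(z_i)}\bigr).
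\]
The expectation in the statement equals
\[
 \sum_{\tau\in\cT}\int_{A_\tau+\eps\tau}\prod_ip(z_i-\eps\tau_i)\,dz
 \le\int n(z)\prod_ip_\eps(z_i)\,dz .
\]
By \eqref{eq:s}, this is at most $e^{\kappa N}$.
\end{proof}

We can now define the constant in the main theorems. Let $\eta$ be given by
Lemma~\ref{lem:isolation} with $\kappa=(b\log2)/(2D)$, and put
\[
 \theta:=\eta b/8 .
\]
It depends only on $\lambda$, $D$ and $b$.

\begin{proposition}\label{prop:gap}
Let $X$ be a finite graph of maximal degree at most $D$ with $|X|>4/b$. Let $Z$
be a subgroup of $\{\pm1\}^{E(X)}$ that contains $B(X)$ with index at least
$2^{b|X|/2}$. Then
\[
 \E M(Z)\ge\E M(B(X))+2\theta|X| .
\]
\end{proposition}

\begin{proof}
Put $N:=|E(X)|$ and $B:=B(X)$. Then $b|X|/2\le N\le D|X|/2$. Since $\lambda$
is symmetric, $M(cB)$ has the same law as $M(B)$ for every $c\in Z$. Thus the
nonnegative variables $M(Z)-M(cB)$ all have the same mean $\delta$.

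Suppose that $\delta\le\eta N/2$. By Markov's inequality, each coset contains,
with probability at least $1/2$, an element $\tau$ with
$\langle J,\tau\rangle\ge M(Z)-\eta N$. The expected number of such elements
of $Z$ is therefore at least $2^{b|X|/2-1}$. By Lemma~\ref{lem:isolation} it is
at most $e^{\kappa N}\le2^{b|X|/4}$. This contradicts $|X|>4/b$. So
$\delta>\eta N/2\ge2\theta|X|$.
\end{proof}

The typical optimum could depend on the model sequence, so we start from a
sequence for which it is nearly as large as possible. Put
\[
 e_*:=\sup_{(X_n)}\ \limsup_{n\to\infty}\frac{\E M(B(X_n))}{|X_n|}
 \le\frac{Dm}2 ,
\]
where the supremum is over all model sequences. Passing to a subsequence, fix
a model sequence $(X_n)$ for which the ratio has limit at least $e_*-\theta$.
Take $L_n$ from Lemma~\ref{lem:twists}, and write $Z_n:=Z_{L_n}(X_n)$.
Proposition~\ref{prop:gap} gives
\begin{equation}\label{eq:high}
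 \liminf_{n\to\infty}\frac{\E M(Z_n)}{|X_n|}\ge e_*+\theta .
\end{equation}
On the other hand, Lemma~\ref{lem:cover} and the definition of $e_*$ give
\begin{equation}\label{eq:low}
 \limsup_{n\to\infty}\ \max_{c\in Z_n}\frac{\E M(B(X_n^c))}{|X_n^c|}\le e_* .
\end{equation}
In \eqref{eq:low} the couplings on the two sheets are independent.

\section{Random covers and the resampling construction}

\subsection{The optimal cover}

Put independent couplings of law $\lambda$ on $X_n$. Let $c\in Z_n$ attain
$M(Z_n)$, with ties broken by a fixed order, and set
\[
 Y_n:=X_n^c .
\]
Let $J^0$ be the lift of the couplings to $Y_n$. Now resample the coupling of
each edge of $Y_n$ from $\lambda$ at the times of an independent Poisson clock
of rate one. Write $J^t$ for the couplings at time $t$, and $H_n$ for the
energy on $Y_n$.

\begin{lemma}\label{lem:ends}
For every fixed $t\ge0$, as $n\to\infty$,
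\begin{align*}
 |Y_n|^{-1}\,\E\max_\sigma H_n(J^0,\sigma)&\ge e_*+\theta-o(1),\\
 |Y_n|^{-1}\,\E\max_\sigma H_n(J^t,\sigma)&\le e_*+|h|+Dme^{-t}+o(1).
\end{align*}
\end{lemma}

\begin{proof}
Consider the configuration $\sigma_{(u,s)}=s$. It has total magnetization
zero, and its value on either lift of an edge $e$ is $c_e$. Its energy at time
$0$ is therefore $2M(Z_n)$. The first bound follows from \eqref{eq:high}.

For the second bound, replace each coupling that has not been resampled by
time $t$ with a fresh sample. Given $Y_n$, the resulting couplings are
independent with law $\lambda$. The replacement changes each coupling by at
most $2me^{-t}$ in mean, and there are at most $D|Y_n|/2$ edges. The field
contributes at most $|h|\,|Y_n|$. Now apply \eqref{eq:low}.
\end{proof}

\subsection{Local limits}

Choose $r_n\to\infty$ so slowly that $2r_n+1\le L_n$ and the proportion of
$r_n$-good vertices of $X_n$ tends to one. Independently of everything else,
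choose a uniform root $x=(\bar x,s)\in O_n\times\{\pm1\}$.

If $\bar x$ is $r_n$-good, use the chart $\varphi_x$ to pull the coupling
processes back to $B_G(o,r_n)$. On all remaining edges of $G$, put independent
stationary resampling processes. If $\bar x$ is not $r_n$-good, do this on
every edge. Completing a chart with independent noise, so that the marginal
law is exact, is a device used by Liu for Poisson processes \cite{Liu}. We
will also pull back random spin configurations on $Y_n$, chosen independently
of the root, and extend them by $+1$.

\begin{proposition}\label{prop:limit}
The following statements hold.
\begin{enumerate}
\item[(i)] For every $n$, the coupling processes on the edges of $G$ are
independent stationary resampling processes. In particular, $J^t$ has law $P$
for each $t$.
\item[(ii)] The joint laws of the pulled-back couplings at countably many
times, together with countably many spin configurations, are tight. Every
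subsequential limit is $\Gamma$-invariant.
\item[(iii)] Let $f_n(e)$ be random variables indexed by the edges of $Y_n$,
independent of the root, with $\sup_{n,e}\E|f_n(e)|<\infty$. Then
\[
 \frac1{|Y_n|}\sum_{e\in E(Y_n)}\E f_n(e)=\Av_e\E f_n(\varphi_x(e))+o(1),
\]
where an undefined term is read as zero. The analogous statement holds for
sums over vertices.
\end{enumerate}
\end{proposition}

\begin{proof}
Condition on a root with $\bar x$ good. By Lemma~\ref{lem:cover}, the ball
around $x$ projects isomorphically onto the ball around $\bar x$, whatever $c$
is. The initial couplings in the chart are thus the couplings of a
deterministic family of distinct edges of $X_n$. Given all the initial
couplings, the clocks and new values in the chart are independent and have
their usual laws. This proves (i), and tightness follows.

The bijections of Lemma~\ref{lem:base} lift to $Y_n$. Their exceptional sets
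lie over deterministic subsets of $X_n$ of size $o(|X_n|)$. Hence
$\varphi_x(go)$ is asymptotically a uniform root, and the local picture seen
from it is a translate of the picture seen from $x$. This gives invariance.
Finally, as $x$ ranges over the roots, $v$ over $V_0$, and $e$ over the edges
at $v$, the edge $\varphi_x(e)$ covers each nonexceptional edge of $Y_n$
exactly twice. There are $(1+o(1))|Y_n|/k$ roots, so (iii) follows.
\end{proof}

By (i), a function of finitely many coordinates that is bounded by a constant
times $1+\sum|J^t_e|$ is uniformly integrable along the sequence. If it is
almost everywhere continuous for the limit law, its expectations converge. We
use this without further comment.

\section{An ensemble with negative drift}

\begin{proposition}\label{prop:negative}
If \eqref{eq:region} holds, there is a pure-state ensemble $\rho$ with
$\mathcal D(\rho)<0$.
\end{proposition}

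\begin{proof}
Put $a:=\beta\theta-\beta|h|-\log2>0$, and choose $T>0$ with
$\beta Dme^{-T}\le a/2$. Define
\[
 F_n(t):=\frac1{|Y_n|}\,\E\log\sum_\sigma e^{\beta H_n(J^t,\sigma)} .
\]
The logarithm lies between $\beta\max H_n$ and $\beta\max H_n+|Y_n|\log2$. So
Lemma~\ref{lem:ends} gives
\[
 F_n(T)-F_n(0)\le-a/2+o(1).
\]

Let $\langle\cdot\rangle_t$ denote the Gibbs average on $Y_n$ with couplings
$J^t$. The logarithm of the partition function is $\beta$-Lipschitz in each
coupling. Dynkin's formula for the resampling process therefore gives
$F_n(T)-F_n(0)=\int_0^TK_n(t)\,dt$, where
\[
 K_n(t):=\frac1{|Y_n|}\sum_{e\in E(Y_n)}\E\int
 \log\bigl\langle e^{\beta(y-J_e^t)\sigma_e}\bigr\rangle_t\,d\lambda(y).
\]
For all large $n$ we can thus choose $t_n\in[0,T]$ with
\begin{equation}\label{eq:Kn}
 K_n(t_n)\le-\frac a{3T}.
\end{equation}

Sample $\sigma$ from the Gibbs measure on $Y_n$ with couplings $J^{t_n}$. Let
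$\nu$ be a subsequential limit of the pulled-back laws of $(J^{t_n},\sigma)$.
It is invariant and has first marginal $P$. If $f(J,\sigma)$ is bounded,
continuous and local, then so is $\gamma_\Lambda^Jf$, and the two functions
have the same expectation as soon as the chart is large enough. Hence
$\nu(\cdot\mid J)\in\cG(J)$ almost surely.

For a finite set $\Lambda$ containing $V_0$ and its neighbors, define
\[
 d_{e,\Lambda}(J,\sigma):=\int\log
 \gamma_\Lambda^J\bigl(e^{\beta(y-J_e)\sigma_e}\bigm|\sigma\bigr)\,d\lambda(y).
\]
This function is continuous and local, and it is bounded by $\beta(m+|J_e|)$.
On $Y_n$, Jensen's inequality gives
\[
 \log\langle f\rangle_t
 =\log\langle\gamma_{\varphi_x(\Lambda)}f\rangle_t
 \ge\langle\log\gamma_{\varphi_x(\Lambda)}f\rangle_t
\]
for every positive $f$. Combining this with \eqref{eq:Kn} and
Proposition~\ref{prop:limit}(iii), we obtain
\begin{equation}\label{eq:dLambda}
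 \Av_e\int d_{e,\Lambda}\,d\nu\le-\frac a{3T}.
\end{equation}

Let $\alpha$ be the conditional law of $\sigma$ under $\nu$, given the
intersection over finite $\Lambda$ of the $\sigma$-algebras generated by $J$
and $\sigma|_{V\setminus\Lambda}$. This intersection is preserved by $\Gamma$,
so the law $\rho$ of $(J,\alpha)$ is invariant. By backward martingale
convergence, $\gamma_{\Lambda_j}^J(\cdot\mid\sigma)\to\alpha$ almost surely
along any exhaustion. By (G2), $\alpha$ is pure. Dominated convergence in
\eqref{eq:dLambda} now gives $\mathcal D(\rho)\le-a/(3T)$.
\end{proof}

\section{Vanishing of the drift for countably many states}

This section uses neither soficity nor the Betti number. The argument is a
form of the Mautner phenomenon: invariance under translations implies
invariance under changes that become negligible when translated far away.

Let $q$ be a probability measure on $\cX$ with first marginal $P$, and let
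$q_J$ be its conditional law given $J$. For a finite set $S\subset E$, define
$R_Sq$ as follows. Sample $(J,\alpha)$ from $q$, obtain $J'$ by resampling the
couplings in $S$ independently, and let $R_Sq$ be the law of
$(J',T_{J,J'}\alpha)$. We have
\[
 R_SR_{S'}=R_{S\cup S'},\qquad g_*R_Sq=R_{gS}\,g_*q .
\]
The pair $(J,J')$ is exchangeable, so
\begin{equation}\label{eq:conditional}
 (R_Sq)_J=\E\bigl[(T_{J',J})_*q_{J'}\bigm|J\bigr].
\end{equation}
We write $R_e$ for $R_{\{e\}}$. Fix a bounded metric $\dist$ for the weak
topology on spin measures, and let $W$ be the associated Wasserstein metric.

\begin{lemma}\label{lem:far}
For every pure-state ensemble $\rho$,
\[
 \E\,W\bigl((R_e\rho)_J,\rho_J\bigr)\longrightarrow0
 \qquad\text{as }e\to\infty .
\]
\end{lemma}

\begin{proof}
By \eqref{eq:conditional}, convexity of $W$ and exchangeability, the
expectation is at most
\[
 \E\,W(\rho_{J'},\rho_J)+\E\dist(T_{J,J'}\alpha,\alpha),
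\]
where $(J,\alpha)$ has law $\rho$ and $J'$ is $J$ resampled at $e$. The map
$J\mapsto\rho_J$ is measurable with values in a compact metric space. It can
therefore be approximated in probability by maps that depend on finitely many
couplings. So the first term tends to zero.

For the second term, let $f$ be a local function of the spins. Let $\Lambda$
be a finite set that contains its support and no endpoint of $e$. The density
$w$ defining $T_{J,J'}$ does not depend on the spins in $\Lambda$, so
$\alpha(fw)=\alpha(w\,\gamma_\Lambda^Jf)$. Hence
\[
 |(T_{J,J'}\alpha)(f)-\alpha(f)|
 \le e^{2\beta|J'_e-J_e|}\,\alpha\bigl(|\gamma_\Lambda^Jf-\alpha(f)|\bigr).
\]
The law of the first factor does not depend on $e$. By (G2), the second factor
tends to zero almost surely as $\Lambda\uparrow V$. Thus the left side tends
to zero in probability as $e\to\infty$.
\end{proof}

For the rest of this section, assume that $\ex\cG(J)$ is almost surely
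countable, and let $\rho$ be an ergodic pure-state ensemble. Choose positive
weights $a_S$, indexed by all finite sets $S\subset E$ including the empty
set, with sum one. Put
\[
 q:=\sum_Sa_SR_S\rho .
\]
Almost surely $q_J$ is purely atomic. Let $C_J\subset\ex\cG(J)$ be its set of
atoms.

\begin{lemma}\label{lem:isolated}
For $\rho$-almost every $(J,\alpha)$, the state $\alpha$ is an isolated point
of $C_J$.
\end{lemma}

\begin{proof}
Let $I$ be the set of pairs $(J,\alpha)$ such that $q_J(\{\alpha\})>0$ and
some ball around $\alpha$ has $q_J$-measure exactly $q_J(\{\alpha\})$. This set
is Borel, and for almost every $J$ its section consists of the isolated points
of $C_J$.

A nonempty subset of a countable Polish space has an isolated point, since
otherwise its closure would be a nonempty perfect set. By (G1), this applies
to $C_J$. Hence $q(I)>0$.

We have $R_Sq=\sum_{S'}a_{S'}R_{S\cup S'}\rho\ll q$. It follows that
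$T_{J,J'}C_J\subset C_{J'}$ almost surely when $J'$ is $J$ resampled on $S$.
Exchanging $J$ and $J'$ gives equality. Since $T_{J,J'}$ is a homeomorphism,
it matches the isolated points of the two sets. Therefore $R_S\rho(I)=\rho(I)$
for every $S$, and so $\rho(I)=q(I)>0$.

For $g\in\Gamma$, the measure $g_*q=\sum_Sa_SR_{gS}\rho$ is equivalent to $q$.
Thus $C_{gJ}=gC_J$ almost surely, and $I$ is invariant modulo $\rho$-null
sets. Ergodicity gives $\rho(I)=1$.
\end{proof}

\begin{proposition}\label{prop:zero}
Under these assumptions, $R_e\rho=\rho$ for every edge $e$, and
$\mathcal D(\rho)=0$.
\end{proposition}

\begin{proof}
Choose translates $e_j=g_je$ tending to infinity. By Lemma~\ref{lem:far}, we
may pass to a subsequence along which $(R_{e_j}\rho)_J\to\rho_J$ weakly for
almost every $J$. All these measures are concentrated on $C_J$. By
Lemma~\ref{lem:isolated}, every atom of $\rho_J$ is isolated in $C_J$, so the
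masses at that atom converge. Since $\rho_J$ is purely atomic, the convergence
holds in total variation. Integrating over $J$ and using invariance, we get
\[
 \|R_e\rho-\rho\|=\|R_{e_j}\rho-\rho\|\longrightarrow0 .
\]

Now put $\Psi(J,\alpha):=-\log\alpha(e^{-\beta J_e\sigma_e})$, so that
$|\Psi|\le\beta|J_e|$. If $J'$ differs from $J$ only at $e$, then
\[
 \Psi(J',T_{J,J'}\alpha)-\Psi(J,\alpha)
 =\log\alpha\bigl(e^{\beta(J'_e-J_e)\sigma_e}\bigr).
\]
Taking expectations gives
\[
 \int d_e\,d\rho=\int\Psi\,dR_e\rho-\int\Psi\,d\rho=0 .\qedhere
\]
\end{proof}

\section{Proofs of the main theorems}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The set of $J$ for which $\ex\cG(J)$ is uncountable is analytic, because $\cX$
is Borel \cite[Theorem~29.19]{Kechris}. It is also invariant, so its
probability is $0$ or $1$.

Proposition~\ref{prop:negative} gives an ensemble with negative drift. The
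drift is the integral of a fixed integrable function, so some ergodic
component is also an ensemble with negative drift. By
Proposition~\ref{prop:zero}, the set $\ex\cG(J)$ cannot be almost surely
countable. It is therefore almost surely an uncountable Polish space, and it
has the cardinality of the continuum.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ground}]
Let $\cE$ be the set of energy densities of ergodic ground-state ensembles.
Choose $T>0$ with $Dme^{-T}<\theta-|h|$. For $t\in[0,T]$, let $\sigma^t$
maximize $H_n(J^t,\cdot)$ on $Y_n$, with ties broken by a fixed order.

Fix a countable dense set $\mathsf Q\subset[0,T]$ containing $0$ and $T$. Let
$\nu$ be a subsequential limit of the pulled-back laws of
$\omega=(J^t,\sigma^t)_{t\in\mathsf Q}$. The ground-state inequalities are
closed local conditions, so each $\sigma^t$ is almost surely a ground state
for $J^t$. Let $\cI$ be the invariant $\sigma$-algebra of $\nu$, and put
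\[
 u(t):=\E\bigl[U(J^t,\sigma^t)\bigm|\cI\bigr],\qquad t\in\mathsf Q .
\]
Lemma~\ref{lem:ends} and Proposition~\ref{prop:limit}(iii) give
$\E u(0)>\E u(T)$.

We first claim that, for $s,t\in\mathsf Q$,
\begin{equation}\label{eq:switch}
 u(t)\ge\E\bigl[U(J^t,\sigma^s)\bigm|\cI\bigr].
\end{equation}
Let $A\in\cI$. Approximate $A$ in measure by an event $A'$ that depends on
finitely many coordinates and whose boundary is $\nu$-null. For $g\in\Gamma$
and $v\in V_0$, define
\[
 \widetilde\sigma_{gv}:=
 \begin{cases}
 \sigma^s_{gv},&g^{-1}\omega\in A',\\
 \sigma^t_{gv},&g^{-1}\omega\notin A'.
 \end{cases}
\]
This is a local equivariant rule. We can apply it on $Y_n$ at all vertices
that are good for a sufficiently large fixed radius, and keep $\sigma^t$
elsewhere. Since $\sigma^t$ is optimal on $Y_n$, passing to the limit gives
\[
 \E\,U(J^t,\widetilde\sigma)\le\E\,U(J^t,\sigma^t).
\]
Now let $\nu(A\triangle A')\to0$. Because $A$ is invariant, $\widetilde\sigma$
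converges in probability to the configuration that equals $\sigma^s$ on $A$
and $\sigma^t$ off $A$. Hence
$\E[\mathbf 1_AU(J^t,\sigma^s)]\le\E[\mathbf 1_AU(J^t,\sigma^t)]$, which proves
\eqref{eq:switch}.

By Proposition~\ref{prop:limit}(i), the pairs $(J^s_e,J^t_e)$ are independent
and identically distributed, and so they form an ergodic factor. Also
$\E|J^t_e-J^s_e|\le2m|t-s|$. Applying \eqref{eq:switch} in both directions, we
obtain
\[
 |u(t)-u(s)|\le\E\bigl[\Av_e|J^t_e-J^s_e|\bigm|\cI\bigr]\le Dm|t-s| .
\]
Thus $u$ extends almost surely to a Lipschitz function on $[0,T]$, and this
function is nonconstant with positive probability.

Suppose that $\cE$ is contained in a Borel set $\mathcal N$ of Lebesgue
measure zero. Fix any $t\in[0,T]$. Pass to a further subsequence and repeat the
construction with $\mathsf Q\cup\{t\}$. The new limit has $\nu$ as a factor.
The variables $u(s)$, $s\in\mathsf Q$, are unchanged, because conditional
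expectation onto the invariant $\sigma$-algebra can be computed in a factor.
By the Lipschitz bound, the extended value $u(t)$ is the mean of
$U(J^t,\sigma^t)$ in the ergodic component of the new limit. Almost every
component projects to an ergodic ground-state ensemble. So
$u(t)\in\mathcal N$ almost surely.

By Fubini's theorem, almost surely $u(t)\in\mathcal N$ for almost every $t$. A
Lipschitz function maps null sets to null sets, so $u([0,T])$ is almost surely
null. This is impossible when $u$ is nonconstant. Hence $\cE$ has positive
outer measure.

Finally, suppose that almost every $J$ had only countably many ground states.
Integrating counting measure on the ground states against $P$ would give a
$\sigma$-finite measure, by the Lusin--Novikov theorem. Every ground-state
ensemble would be absolutely continuous with respect to it. Distinct ergodic
ensembles are mutually singular, so there would be only countably many, and
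$\cE$ would be countable. By the zero--one law used in the previous proof, the
compact set of ground states is therefore almost surely uncountable. It then
has the cardinality of the continuum.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:lattices}]
By Selberg's lemma, the symmetry group has a torsion-free
orientation-preserving subgroup $\Gamma$ of finite index. It acts freely on
the plane and is the fundamental group of a closed surface of genus $g\ge2$.
Such a group is residually finite, hence sofic, and
$b_1^{(2)}(\Gamma)=2g-2>0$.
\end{proof}

\section{The role of the geometric hypothesis}

Theorem~\ref{thm:ground} separates hyperbolic from Euclidean lattices. We
include the standard boundary estimate that shows this.

\begin{proposition}
If $\Gamma$ is amenable, then for each $h$ all ground-state ensembles have the
same energy density.
\end{proposition}

\begin{proof}
Let $(F_j)$ be a F{\o}lner sequence such that $\Lambda_j:=F_jV_0$ has edge
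boundary of size $o(|\Lambda_j|)$. Let $H_j$ be the part of the energy that
involves only spins in $\Lambda_j$. If $\sigma$ is a ground state, comparison
with a maximizer of $H_j$ gives
\[
 0\le\max_{\sigma'}H_j(J,\sigma')-H_j(J,\sigma)
 \le2\sum_{e\in\partial\Lambda_j}|J_e| .
\]
By invariance, the energy density of any ground-state ensemble is therefore
\[
 \lim_{j\to\infty}|\Lambda_j|^{-1}\,\E\max_{\sigma'}H_j(J,\sigma'),
\]
which does not depend on the ensemble.
\end{proof}

\begin{remark}
The random-cluster comparison of \cite[Chapter~3]{Newman} gives a unique Gibbs
state almost surely when $\beta$ is small, for every $h$. Thus
Theorem~\ref{thm:main} yields a phase transition along each line of constant
field with $0<|h|<\theta$.
\end{remark}

\begin{remark}
Our results concern the set of all infinite-volume Gibbs states. They do not
assert replica symmetry breaking for independent couplings on finite
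quotients, and they do not locate a de Almeida--Thouless line. We also leave
open the case of nonamenable groups with $b_1^{(2)}(\Gamma)=0$, such as
lattices of hyperbolic three-space, and the case of $\pm J$ couplings.
Lemma~\ref{lem:twists} is unavailable in the first case, and our proof of
Lemma~\ref{lem:isolation} does not apply in the second.
\end{remark}

\appendix
\section{Counting twists}

We prove Lemma~\ref{lem:twists} by L\"uck's approximation argument
\cite{Luck}, which was extended to sofic groups by Elek and Szab\'o
\cite{ES}.

Let $\ell^2_-(E)$ be the space of square-summable antisymmetric functions on
the oriented edges of $G$, and let $\chi^e$ be the unit vector of the edge
$e$. For a $\Gamma$-equivariant operator $A$ on this space, put
\[
 \tr A:=\Av_e\langle A\chi^e,\chi^e\rangle .
\]
This is the von Neumann trace divided by $k$.

The gradients that lie in $\ell^2_-(E)$ form the orthogonal sum of two
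subspaces. The first is the closure of $\nabla\ell^2(V)$. It is equivariantly
isomorphic to $\ell^2(V)$ by polar decomposition, so its projection has trace
$1$. The second consists of the gradients of harmonic functions of finite
Dirichlet energy. It is the first reduced $\ell^2$-cohomology of $\Gamma$ (see
\cite{BV}), so its projection has trace $b$.

\begin{proof}[Proof of Lemma~\ref{lem:twists}]
Fix $L$. Orient the edges of $X_n$ and its cycles of length at most $L$. Let
$\partial_n$ be the signed incidence matrix whose rows are indexed by these
cycles and whose columns are indexed by the edges. Put
$\Delta_n:=\partial_n^*\partial_n$, and let $\Delta$ be the corresponding
operator on $\ell^2_-(E)$. These operators are positive, and their norms are
bounded by a constant $K=K(D,L)\ge2$. Every gradient in $\ell^2_-(E)$ lies in
$\ker\Delta$.

Let $\mu_n$ be the eigenvalue counting measure of $\Delta_n$ divided by
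$|X_n|$, and let $\mu$ be the spectral measure of $\Delta$ with respect to
$\tr$. Then $\mu(\{0\})\ge1+b$. The diagonal entries of powers of $\Delta_n$
are determined by balls of bounded radius. So the moments of $\mu_n$ converge
to those of $\mu$, and $\mu_n\to\mu$ weakly on $[0,K]$.

The product of the nonzero eigenvalues of $\Delta_n$ is a positive integer. For
$0<\eps<1$ this gives
\[
 \mu_n((0,\eps))\le\frac{D\log K}{2\log(1/\eps)} .
\]
Weak convergence gives $\liminf_n\mu_n([0,\eps))\ge\mu(\{0\})$. Letting
$\eps\to0$, we obtain
\[
 \liminf_{n\to\infty}\frac{\dim_\R\ker\partial_n}{|X_n|}\ge1+b .
\]

The group $Z_L(X_n)$ is the kernel of $\partial_n$ modulo $2$, and reduction
modulo $2$ cannot increase the rank of an integer matrix. Also
$|B(X_n)|\le2^{|X_n|}$. Hence
\[
 \liminf_{n\to\infty}\frac{\log_2[Z_L(X_n):B(X_n)]}{|X_n|}\ge b
\]
for every fixed $L$. The lemma follows by letting $L=L_n$ tend to infinity
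sufficiently slowly.
\end{proof}

\end{document}
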